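\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{propose}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\av}{\operatorname{av}}

\begin{document}

\title{The Huang--Yang Formula for Fermions\\ with Attractive Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Huang--Yang formula for the ground state energy of the dilute Fermi gas without a sign condition on the pair potential. For bounded potentials of finite range the formula holds at every strength of the attraction below the threshold for many--particle binding, and it fails above that threshold. The scattering length may be negative.
\end{abstract}

\section{Introduction}

Giacomelli, Hainzl, Nam and Seiringer \cite{ghns1,ghns2} established the formula of Huang and Yang \cite{hy}, which gives the ground state energy of a dilute Fermi gas to second order in the scattering length $a$; see also \cite{cwz}. The first order is due to Lieb, Seiringer and Solovej \cite{lss}, with later improvements in \cite{fghp,gia}. All these works take the pair potential non--negative, which forces $a\geq0$. In physics the formula is also used with $a<0$, for example for cold atoms on the BCS side of a Feshbach resonance \cite{gps}. That regime has been studied rigorously within BCS theory \cite{hs}, but to our knowledge not even the term linear in $a$ has been derived from the many--particle Hamiltonian. Our purpose is to remove the sign condition. Theorems~\ref{th:1} and \ref{th:2} show that the formula holds as long as the attraction stays strictly below the strength at which clusters of particles begin to bind.

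For bosons Lieb and Yngvason \cite{ly} conjectured that the absence of many--particle bound states can replace positivity of the potential. Lee \cite{lee} and Yin \cite{yin} confirmed this at leading order for small negative parts. A potential that binds no bosons has $a\geq0$ \cite{sei}, so the case $a<0$ is peculiar to fermions.

The plan of the proof comes from Gridnev's work on zero energy bound states \cite{gri}. There the absence of binding in the subsystems is used twice: it gives a no--clustering theorem for spreading states of low energy, and it allows one to solve the equation of each particle pair with a uniformly bounded inverse. We carry both steps over to the thermodynamic limit. The no--clustering theorem becomes a pointwise bound on the correlation functions of all low energy states of the gas (Theorem~\ref{th:3} in the Appendix). It needs a new proof, because the number of particles is unbounded and positivity arguments are not available for fermions. The pair equation then gives the pair correlation at short distances, and the energy follows by integration over a coupling constant. This last step is known in physics as Tan's adiabatic relation \cite{tan}. The results on repulsive gases are not used.

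We consider fermions with $q\geq2$ spin states. Let $v$ be a real, even, bounded function on $\R^3$ with compact support, and let $v_\pm:=\max(\pm v,0)$. On $\bigwedge^NL^2(\R^3;\mathbb{C}^q)$ we set
\begin{equation}
H_N(\lambda)=H_0+V_+-\lambda V_-,\qquad H_0=-\sum_{i}\Delta_i,\qquad V_\pm=\sum_{i<j}v_\pm(x_i-x_j).
\end{equation}
We write $V:=V_+-V_-$, $|V|:=V_++V_-$ and $v_\lambda:=v_+-\lambda v_-$. Inequalities between operators are meant in the sense of forms.

\begin{definition}
The critical coupling of $v$ is
$\lambda_{cr}:=\sup\{\lambda\geq0:\ H_N(\lambda)\geq0\text{ for all }N\}$.
The potential $v$ is subcritical if $\lambda_{cr}>1$.
\end{definition}

Thus $v_\lambda$ is subcritical for $0\leq\lambda<\lambda_{cr}$, and every $v\geq0$ is subcritical.

\begin{definition}
The scattering length of a subcritical potential is given by
\begin{equation}\label{scat}
8\pi a(v):=\inf_{\phi\in C_0^\infty(\R^3)}\int\bigl(2|\nabla\phi|^2+v|1-\phi|^2\bigr).
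\end{equation}
\end{definition}

\begin{propose}
For every $q$ there are subcritical potentials with $a<0$.
\end{propose}
\begin{proof}
Let $N'$ be the number of particles that have a neighbour within distance 1. We first show that $N'\leq CH_0$ with $C$ independent of $N$. Take nested grids of cubes with sides $2^{j+3}$, $j\geq0$. Put $P_j:=\sum_Qn_Q\min(n_Q-1,q)$, where $Q$ runs through the $j$th grid and $n_Q$ counts the particles in $Q$.

Consider the contribution to $P_j$ of the eight subcubes of a cube $Q$ of the grid $j+1$. Fix which particles lie in $Q$, and the positions of the others. If $n_Q>q$, the Pauli principle and the Neumann gap bound this contribution by $C4^j$ times the kinetic energy in $Q$. If $n_Q\leq q$, its average over $Q^{n_Q}$ is $n_Q(n_Q-1)/8$. By the Poincar\'e inequality it is then at most $n_Q(n_Q-1)/6$ plus $C4^j$ times the kinetic energy in $Q$. Hence $P_j\leq P_{j+1}/6+C4^jH_0$. Since $P_j\leq qN$, iteration gives $P_0\leq CH_0$. Averaging over translations of the grids we get $N'\leq CH_0$.

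Now let $v=\theta\,g*g$, where $\theta>0$ and $g\neq0$ is smooth, real, even, supported in $|x|\leq1/2$ and has integral zero. Then $v$ is positive definite, so $V\geq-v(0)N'/2$, and $\lambda_{cr}\geq1$ for small $\theta$. As $\int v=0$, the integral in (\ref{scat}) is negative for $\phi=tv$ with small $t>0$. It remains negative when $v$ is replaced by $v_\lambda$ with $\lambda<1$ close to 1.
\end{proof}

\section{Main Result}

After a choice of the unit of length our assumption reads as follows.
\begin{itemize}
\item[R1] The potential $v$ is real, even, bounded, supported in $|x|\leq1$ and subcritical.
\end{itemize}
Let $E(N_1,\dots,N_q;L)$ be the ground state energy of $H_0+V$ in a cube of side $L$ with Dirichlet conditions, when $N_\sigma$ particles have spin $\sigma$. Under R1 these energies are non--negative, and they are subadditive for cubes at distance 1. By the standard argument \cite{ruelle} the limit $e(\rho_1,\dots,\rho_q)$ of $L^{-3}E$ for $L\to\infty$, $N_\sigma/L^3\to\rho_\sigma$ exists, is convex and satisfies
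\begin{equation}\label{subadd}
E(N_1,\dots,N_q;L-1)\geq L^3e(N_1/L^3,\dots,N_q/L^3).
\end{equation}
We put $\rho:=\sum_\sigma\rho_\sigma$, $k_\sigma:=(6\pi^2\rho_\sigma)^{1/3}$ and
\begin{equation}\label{I}
I_{\sigma\tau}:=\int\frac{dP}{(2\pi)^3}\left[\frac{\rho_\sigma\rho_\tau}{2P^2}-\int_{\Omega(P)}\frac{dp\,dp'}{(2\pi)^6}\,\frac1{2P^2+2P\cdot(p-p')}\right],
\end{equation}
where $\Omega(P):=\{(p,p'):\ |p|<k_\sigma<|p+P|,\ |p'|<k_\tau<|p'-P|\}$. This is the Huang--Yang integral. It is homogeneous of degree $7/3$ in the densities.

\begin{theorem}\label{th:1}
Let $v$ satisfy R1 and let $a=a(v)$. If $\rho\to0$ with fixed ratios $\rho_\sigma/\rho>0$, then
\begin{equation}\label{main}
e(\rho_1,\dots,\rho_q)=\frac35\sum_\sigma k_\sigma^2\rho_\sigma+\sum_{\sigma<\tau}\Bigl[8\pi a\rho_\sigma\rho_\tau+(8\pi a)^2I_{\sigma\tau}\Bigr]+o(\rho^{7/3}).
\end{equation}
\end{theorem}

The following consequence shows that the range of couplings cannot be enlarged, except possibly by its endpoint.

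\begin{theorem}\label{th:2}
Let $q=2$, $\rho_1=\rho_2$ and $k_F:=(3\pi^2\rho)^{1/3}$. Let $v$ be real, even, bounded and compactly supported. For $0\leq\lambda<\lambda_{cr}$ the gas with the pair potential $v_\lambda$ has the energy per particle
\begin{equation}
\frac e\rho=k_F^2\left[\frac35+\frac2{3\pi}k_Fa+\frac{4(11-2\ln2)}{35\pi^2}(k_Fa)^2+o(k_F^2)\right],\qquad a=a(v_\lambda).
\end{equation}
For $\lambda>\lambda_{cr}$ there is $c>0$ such that $\limsup L^{-3}E\leq-c\rho$ for all small $\rho$.
\end{theorem}
\begin{proof}
The first part follows from Theorem~\ref{th:1} and the classical value $(8\pi)^2I_{12}=4(11-2\ln2)k_F^7/(105\pi^4)$ of the integral, see \cite{hy,ghns1}. For $\lambda>\lambda_{cr}$ some $H_N(\lambda)$ has a compactly supported state with negative energy and definite spin populations. At low density we can fill the cube with equally many copies of this state and of its spin--reversed image, placed so that they do not interact.
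\end{proof}

We make no claim about $\lambda=\lambda_{cr}$ or about hard cores. The theorems also say nothing about pairing, whose contribution to the energy is expected to be exponentially small.

Let us introduce the objects used in the proof. For $0\leq\xi\leq1$ put $w:=\xi v$. By R1 we have $V_-\leq\lambda^{-1}(H_0+V_+)$ for some $\lambda>1$. Hence there is $\epsilon>0$ such that for all $N$ and $\xi$
\begin{equation}\label{margin}
H_0+\xi V\geq\epsilon\,(H_0+\xi|V|).
\end{equation}
All estimates below are uniform in $\xi$.

Since $q\geq2$, the case $N=2$ of (\ref{margin}) gives $\hh:=-2\Delta+w\geq-2\epsilon\Delta$ on both even and odd functions. Let $g_0(x):=1/(8\pi|x|)$. For bounded $F$ the function $\phi=\hh^{-1}wF\in\dot H^1(\R^3)$ satisfies $\|\phi\|_6\leq C\|F\|_\infty$ and $\phi=g_0*(wF-w\phi)$, so that $|\phi(x)|\leq C\|F\|_\infty/(1+|x|)$. Therefore
\begin{equation}\label{R}
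\mathcal{R}:=1-\hh^{-1}w\quad\text{is a bounded inverse of}\quad F\mapsto F+g_0*(wF)
\end{equation}
on bounded functions in the unit ball. It preserves parity, and it plays the role of the operator $R_\tau$ in \cite{gri}. The function $f:=1-\hh^{-1}w$ solves $\hh f=0$, and $1-f$ is the minimizer in (\ref{scat}) for $w$. So $f\geq0$, and $C^{-1}\leq f\leq C$ by Harnack's inequality. Moreover
\begin{equation}\label{alpha}
\alpha:=8\pi a(w)=\int wf,\qquad\frac{d\alpha}{d\xi}=\int vf^2 .
\end{equation}

We work in the fermionic Fock space over the torus $\Lambda$ of side $L$, with periodized potentials, annihilation operators $c_{x\sigma}$ and number operators $N_\sigma$. Let $e_L(\xi)$ be the minimum of $L^{-3}\omega(H_0+\xi V)$ over all mixed states $\omega$ with $\omega(N_\sigma)=\rho_\sigma L^3$. By Lemma~\ref{lem:torus} below there are a translation invariant minimizer $\omega$ and numbers $\mu_\sigma$ such that $\omega$ is supported in the kernel of
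\begin{equation}\label{K}
K:=H_0+\xi V-\sum_\sigma\mu_\sigma N_\sigma-E_0\geq0,\qquad|\mu_\sigma|\leq k^2.
\end{equation}
Here $E_0$ is a constant, and $k\geq\max k_\sigma$ is a fixed multiple of $\rho^{1/3}$. Let $\Psi$ be the square root of the density matrix of $\omega$, regarded as a unit vector in the Hilbert--Schmidt class. Then $K\Psi=0$ and $\omega(X)=(\Psi,X\Psi)$. We denote by $\Pi_s$ the spectral projection of $K$ onto $[0,s^2]$. Throughout, $k$ is small and $L$ is large depending on $k$.

Fix a smooth radial function $0\leq\chi\leq1$ with $\chi(p)=1$ for $|p|\leq1$ and $\chi(p)=0$ for $|p|\geq2$. Put $\chi_\kappa(p):=\chi(p/\kappa)$ and
\begin{equation}
d_{x\sigma}:=\chi_\kappa(-i\nabla_x)c_{x\sigma},\qquad\Gamma_x^{\sigma\tau}:=d_{x\tau}d_{x\sigma},\qquad\gamma_\kappa:=\int\frac{dP}{(2\pi)^3}\frac{\chi_\kappa(P)^2}{2P^2},
\end{equation}
\begin{equation}\label{J}
J_{\sigma\tau}(\kappa):=\int\frac{dP}{(2\pi)^3}\int_{\Omega(P)}\frac{dp\,dp'}{(2\pi)^6}\,\frac{\chi_\kappa(p+P)\chi_\kappa(p'-P)}{2P^2+2P\cdot(p-p')} .
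\end{equation}
Finally, let $W_x:=\sum_\tau\int w(x-y)c^*_{y\tau}c_{y\tau}\,dy$. For $c_X:=c_{x_n\sigma_n}\cdots c_{x_1\sigma_1}$, separating $n$ particles from the rest gives
\begin{equation}\label{hier}
c_XK=\Bigl(-\Delta_X+\sum_{i<j}w(x_i-x_j)+\sum_i(W_{x_i}-\mu_{\sigma_i})+K\Bigr)c_X .
\end{equation}
The eigenfunctions of $K$ lie in $W^{2,p}$ for all $p<\infty$, and $\Pi_s$ has finite rank. So $c_X\Pi_s$ is a continuous function of the positions.

\begin{proof}[Proof of Theorem~\ref{th:1}]
The function $e_L$ is concave, and $L^{-3}\omega(V)$ is a supergradient, which is bounded by Theorem~\ref{th:3}. Hence $e_L$ is Lipschitz, and for almost all $\xi$
\begin{equation}
e_L'(\xi)=\frac12\sum_{\sigma,\tau}\int v(r)\,\|c_{-r/2,\tau}\,c_{r/2,\sigma}\Psi\|^2dr .
\end{equation}
Fix $M\geq8$ and insert Lemma~\ref{lem:pair} with $s=k$ and $\kappa=Mk$. The term linear in $\Gamma'$ drops out because $vf$ is even, and $\Gamma^{\sigma\sigma}_0=0$. Using (\ref{alpha}) and then Lemma~\ref{lem:contact} we get
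\begin{align}
e_L'(\xi)&=\frac{d\alpha}{d\xi}(1+2\alpha\gamma_\kappa)\sum_{\sigma<\tau}\|\Gamma_0^{\sigma\tau}\Psi\|^2+O(M^{-1/2}k^7)+o(k^7)\nonumber\\
&=\frac{d\alpha}{d\xi}\sum_{\sigma<\tau}\Bigl[\rho_\sigma\rho_\tau+2\alpha\bigl(\gamma_\kappa\rho_\sigma\rho_\tau-J_{\sigma\tau}(\kappa)\bigr)\Bigr]+O(M^{-1/2}k^7)+o(k^7).\label{deriv}
\end{align}
The constant in $O(\cdot)$ does not depend on $M$, and $o(\cdot)$ refers to $k\to0$ at fixed $M$.

By scaling, $k^{-7}(\gamma_\kappa\rho_\sigma\rho_\tau-J_{\sigma\tau}(\kappa))$ depends on $M$ but not on $k$. For $|P|\geq4k$ the set $\Omega(P)$ is a product of two balls. Expand the integrand of (\ref{J}) around $p=p'=0$. The constant term cancels against the integrand of $\gamma_\kappa\rho_\sigma\rho_\tau$, the linear term integrates to zero, and the remainder is $O(k^2|P|^{-4})$ uniformly in $M$. By dominated convergence this quantity tends to $k^{-7}I_{\sigma\tau}$ as $M\to\infty$.

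Now integrate (\ref{deriv}) over $0\leq\xi\leq1$, where $\alpha(0)=0$ and $\alpha(1)=8\pi a$. Let first $L\to\infty$ by Lemma~\ref{lem:torus}, then $k\to0$, and finally $M\to\infty$. This gives (\ref{main}).
\end{proof}

\begin{lemma}\label{lem:torus}
For large $L$ there are $\omega$ and $\mu_\sigma$ as described in (\ref{K}), and $K$ has compact resolvent. As $L\to\infty$, $e_L(1)\to e(\rho_1,\dots,\rho_q)$ and $e_L(0)\to\frac35\sum_\sigma k_\sigma^2\rho_\sigma$.
\end{lemma}
\begin{proof}
In this proof $o(1)$ refers to $L\to\infty$. Choose $0\leq\zeta\leq1$ on $\Lambda$, supported in a cube of side $L-1$, equal to 1 outside a set of volume $o(L^3)$, and with $\|\nabla\zeta\|_\infty=o(1)$. For a translation invariant state $\omega$ let $\omega_\zeta$ be its localization, whose reduced density matrices are those of $\omega$ multiplied by $\zeta$ in every variable \cite{lewin}. Passing to $\omega_\zeta$ changes the expectations of $N_\sigma$ and $V_\pm$ by factors $1+o(1)$, and that of $H_0$ by $o(1)\omega(H_0+N)$. Since (\ref{margin}) applies to $\omega_\zeta$, on the torus we have
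\begin{equation}\label{tor}
H_0+\xi V\geq\tfrac\epsilon2(H_0+\xi|V|)-o(1)N .
\end{equation}
At fixed $L$ the kinetic energy grows at least like $N^{5/3}$. So the resolvent is compact and the minimum is attained. Averaging makes the minimizer translation invariant.

As a function of the densities $e_L$ is convex. By (\ref{tor}) and the trial state of free fermions, $|e_L|\leq C\rho^{5/3}$ on $[0,2\rho]^q$. Hence a subgradient $(\mu_\sigma)$ at $(\rho_\sigma)$ satisfies $|\mu_\sigma|\leq C\rho^{2/3}$, and $\omega$ minimizes $H_0+\xi V-\sum\mu_\sigma N_\sigma$.

Mixtures of Dirichlet states are trial states on the torus, so $\limsup e_L(1)\leq e$. Conversely, by (\ref{tor}) the energies of $\omega$ and $\omega_\zeta$ differ by $o(L^3)$. By (\ref{subadd}) and Jensen's inequality the latter is at least $L^3(e+o(1))$. The case $\xi=0$ is the free gas.
\end{proof}

\begin{lemma}\label{lem:pair}
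Let $k\leq s\leq\kappa/4$ with $\kappa$ small. Uniformly in $x,z\in\Lambda$ and $|r|\leq1$ we have in operator norm
\begin{gather}
(c_{x\sigma}-d_{x\sigma})\Pi_s=O(s^3\kappa^{-1/2}),\label{one}\\
c_{z-r/2,\tau}\,c_{z+r/2,\sigma}\Pi_s=(1+\alpha\gamma_\kappa)f(r)\Gamma_z^{\sigma\tau}\Pi_s+\Gamma_z'(r)+O(s^{9/2}\kappa^{-1/2}+\kappa^2s^3).\label{two}
\end{gather}
Here $\Gamma_z^{\sigma\tau}\Pi_s=O(s^3)$, and $\Gamma_z'(r)=O(\kappa s^3)$ is odd in $r$.
\end{lemma}
\begin{proof}
We begin with the interaction between $n\leq2$ selected particles and the rest of the gas. Theorem~\ref{th:3} gives $\|W_xc_X\Pi_s\|\leq Cs^{3(n+1)/2}$. Applied to both $c_{y\tau}\Pi_{s'}$ and $c_{y\tau}c_X\Pi_s$, it also gives $\|\Pi_{s'}W_xc_X\Pi_s\|\leq Cs'^{3/2}s^{3(n+1)/2}$ for small $s'\geq k$. By the first bound this extends to all $s'\geq k$. Since $e^{-tK}=\int_0^\infty te^{-tE}\Pi_{\sqrt E}\,dE$,
\begin{equation}\label{Wbound}
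\|e^{-tK}W_xc_X\Pi_s\|\leq C(t^{-3/4}+k^{3/2})s^{3(n+1)/2}.
\end{equation}
Let $\Phi(z,r)$ be the left side of (\ref{two}), regarded as a periodic function on $\R^6$. Then $\|\Phi\|\leq Cs^3$. Put $W:=W_{z+r/2}+W_{z-r/2}$ and $K':=(K+\mu_\sigma+\mu_\tau)\Pi_s$, so that $\|K'\|\leq3s^2$. Equation (\ref{hier}) reads
\begin{equation}\label{paireq}
\bigl(-\tfrac12\Delta_z-2\Delta_r+K\bigr)\Phi-\Phi K'=-(w(r)+W)\Phi .
\end{equation}

\emph{Step 1.} We claim that for $t\geq0$ and $y\in\R^3$
\begin{equation}\label{slow}
\Bigl\|e^{-tK}\frac{\Phi(z+y,r)+\Phi(z-y,r)}2e^{tK'}-\Phi(z,r)\Bigr\|\leq Ce^{3ts^2}(1+t+y^2)^{3/4}s^{9/2}.
\end{equation}
Cut off $1-f$ smoothly at a distance of order $L$ and periodize. For large $L$ this turns $f$ into a supersolution of the periodic operator $\hh+s^2/2$, bounded above and below by positive constants. Hence the periodic semigroup satisfies $\|e^{-t\hh}\|_{L^\infty\to L^\infty}\leq Ce^{ts^2/2}$. By (\ref{paireq}),
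\[
\Phi=\int_0^\infty e^{-t'(\hh+s^2)}e^{t'\Delta_z/2}e^{-t'K}\bigl[\Phi(K'+s^2)-W\Phi\bigr]dt'.
\]
Define $\mathcal{D}F(z):=\frac12e^{-tK}(F(z+y)+F(z-y))-F(z)$ and $\theta:=t+y^2$. By the spectral theorem and the explicit heat kernel, $\mathcal{D}e^{t'\Delta_z/2}e^{-t'K/2}$ has norm at most $C\min(1,\theta/t')$ on bounded functions. We use the remaining factor $e^{-t'K/2}$ in (\ref{Wbound}) and obtain
\[
\|\mathcal{D}\Phi\|\leq C\int_0^\infty e^{-t's^2/2}\min(1,\theta/t')\bigl(s^5+t'^{-3/4}s^{9/2}\bigr)dt'\leq C(\theta^{3/4}+\theta^{1/4})s^{9/2}.
\]
Together with $\|e^{tK'}-1\|\leq(3ts^2)^{3/4}e^{3ts^2}$ this proves (\ref{slow}).

\emph{Step 2.} Let $G_t$ be the convolution kernel on $\R^6$ with the symbol $e^{-t(p_1^2+p_2^2)}(1-\chi_\kappa(p_1)\chi_\kappa(p_2))$, where $p_1,p_2$ are the momenta of the two particles. The symbol vanishes for $p_1^2+p_2^2\leq\kappa^2$. Treating $t\leq\kappa^{-2}$ and $t\geq\kappa^{-2}$ separately, we find
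\begin{equation}\label{G}
|G_t(X)|\leq Ce^{-t\kappa^2/2}\bigl[t^{-3}e^{-X^2/4t}+\kappa^6(1+\kappa|X|)^{-10}\bigr].
\end{equation}
Let $\Phi_<(z,r):=d_{z-r/2,\tau}\,d_{z+r/2,\sigma}\Pi_s$. Differentiating $G_t*e^{-tK}\Phi e^{tK'}$ in $t$ and using (\ref{paireq}) we get
\begin{equation}\label{duh}
\Phi-\Phi_<=-\int_0^\infty G_t*\bigl[e^{-tK}(w+W)\Phi e^{tK'}\bigr]dt .
\end{equation}
By (\ref{Wbound}), (\ref{G}) and $3s^2\leq\kappa^2/4$, the term with $W$ is $O(s^{9/2}\kappa^{-1/2})$. The analogue of (\ref{duh}) for one particle contains only the term with $W$, and the same estimate proves (\ref{one}).

Let $|r|\leq1$. In the term with $w$ the periodic images of the potential contribute an amount that vanishes as $L\to\infty$. In centre of mass and relative coordinates $G_t(y,r)$ is even in $y$. So (\ref{slow}) allows us to replace $e^{-tK}\Phi(z-y,r')e^{tK'}$ by $\Phi(z,r')$. By (\ref{G}) the error is at most
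\[
Cs^{9/2}\int_0^\infty e^{-t\kappa^2/4}\bigl[(1+t)^{-3/4}+\kappa^3(\kappa^{-2}+t)^{3/4}\bigr]dt\leq Cs^{9/2}\kappa^{-1/2}.
\]
The resulting kernel $\iint G_t(y,r)\,dy\,dt$ has the symbol $(1-\chi_\kappa(p)^2)/2p^2$. For $|r|\leq2$ it equals $g_0(r)-\gamma_\kappa+O(\kappa^3)$. The derivatives of $\Phi_<$ of order $j$ are $O(\kappa^js^3)$. Thus
\[
\Phi+g_0*(w\Phi)=\Gamma_z^{\sigma\tau}\Pi_s+\gamma_\kappa\int w\Phi\,dr'+r\cdot\nabla_r\Phi_<(z,0)+O(s^{9/2}\kappa^{-1/2}+\kappa^2s^3).
\]
At fixed $z$ we apply the operator $\mathcal{R}$ of (\ref{R}) to the matrix elements of this equation. It maps 1 to $f$, and the linear term to an odd function $\Gamma'_z(r)$. It follows first that $\int w\Phi=\alpha\Gamma_z^{\sigma\tau}\Pi_s+O(\kappa s^3)$, and then that (\ref{two}) holds.
\end{proof}

It remains to compute $\|\Gamma_0^{\sigma\tau}\Psi\|^2$ for $\kappa=Mk$. For the rest of this section we measure lengths in units of $1/k$ and energies in units of $k^2$, and keep the same letters. Then $\kappa=M$, $|\mu_\sigma|\leq1$, the densities $\rho_\sigma$ are constants, $w$ has range $k$, $\int|w|\leq Ck$ and $\int wf=\alpha k$. Constants may now depend on $M$ unless we say otherwise. For $1\leq s\leq M/4$ and $|x-y|\leq k$, Theorem~\ref{th:3} and Lemma~\ref{lem:pair} give
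\begin{equation}\label{scaled}
c_X\Pi_s=O(1),\qquad(c_{y\sigma}-d_{x\sigma})\Pi_s=O(k),\qquad\bigl(c_{y\tau}c_{x\sigma}-f(x-y)\Gamma_x^{\sigma\tau}\bigr)\Pi_s=O(k).
\end{equation}
Define $D_{x\sigma}$ like $d_{x\sigma}$, but with the cutoff $\chi_{8M}$, and put
\begin{equation}
j_{x\sigma}:=[c_{x\sigma},\xi V]=W_xc_{x\sigma},\qquad\tilde\jmath_{x\sigma}:=\alpha k\sum_\tau D^*_{x\tau}\Gamma_x^{\sigma\tau}.
\end{equation}
For a function $g$ of the momentum let $\check g(x):=|\Lambda|^{-1}\sum_pg(p)e^{-ipx}$ and $c_\sigma(g):=\int\check g(x)c_{x\sigma}dx$. We write $\|g\|:=\|\check g\|_2=\|c_\sigma(g)\|$. The operators $j_\sigma(g)$ and $\tilde\jmath_\sigma(g)$ are defined in the same way, and $c_p$, $j_p$ denote Fourier coefficients. We omit the spin index when it is fixed.

We shall often use the following consequence of translation invariance. The vectors $c_p\Psi$ with different $p$ are orthogonal. The same holds for $j$, $\tilde\jmath$, $j-\tilde\jmath$ and the adjoints, also after multiplication by a function of $K$.

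\begin{lemma}\label{lem:j}
Let $g$ be supported in $|p|\leq2M$ and let $1\leq s\leq M/4$. Then
\begin{gather}
\|\tilde\jmath(g)\|\leq Ck\|g\|,\label{j1}\\
\|\Pi_s(j(g)-\tilde\jmath(g))^*\Psi\|\leq Ck^2\|g\|_\infty,\label{j2}\\
\|(j(g)-\tilde\jmath(g))\Psi\|\leq Ck^{3/2}\|g\|_\infty.\label{j3}
\end{gather}
\end{lemma}
\begin{proof}
For (\ref{j1}) we bound a cubic operator by its anticommutator, as in \cite{bach,ghns2}. The operator $\tilde\jmath_x$ is odd in fields whose anticommutators decay rapidly, so $\|\{\tilde\jmath_x,\tilde\jmath_y^{\,*}\}\|\leq Ck^2(1+|x-y|)^{-4}$. Hence $\|\tilde\jmath(g)\|^2\leq\|\{\tilde\jmath(g),\tilde\jmath(g)^*\}\|\leq Ck^2\|g\|^2$.

The second relation in (\ref{scaled}) also holds with $D$ in place of $d$. Therefore $\Pi_s(j_x-\tilde\jmath_x)\Pi_s=O(k^2)$, and Parseval's identity gives (\ref{j2}).

By orthogonality it suffices to prove (\ref{j3}) for $g=\chi_{2M}$. The function $\check g(y)\Gamma_y^{\sigma\tau}$ then contains only momenta up to $8M$, so $D^*$ can be replaced by $c^*$ in $\tilde\jmath(g)$. The vector in (\ref{j3}) equals $\sum_\tau\int c^*_{y\tau}\Theta_{y\tau}dy$ with
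\[
\Theta_{y\tau}:=\int\check g(x)w(x-y)c_{y\tau}c_{x\sigma}\Psi\,dx-\alpha k\,\check g(y)\Gamma_y^{\sigma\tau}\Psi .
\]
From now on we include the spin in $y$. Let $\phi(y):=(1+|y|)^{-4}$ and $N_\phi:=\int\phi(y)c_y^*c_y\,dy$. By (\ref{scaled}), $\|\Theta_y\|\leq Ck^2\phi(y)$. The first bound in (\ref{scaled}) with $n=3,4$ gives $\|N_\phi\Theta_y\|\leq Ck\phi(y)$. The anticommutation relations and the Schwarz inequality yield
\begin{align*}
\Bigl\|\int c_y^*\Theta_ydy\Bigr\|^2&=\int\|\Theta_y\|^2dy-\iint(c_{y'}\Theta_y,c_y\Theta_{y'})\,dy\,dy'\\
&\leq\int\|\Theta_y\|^2dy+\int\frac{(\Theta_y,N_\phi\Theta_y)}{\phi(y)}dy\leq Ck^3 .\qedhere
\end{align*}
\end{proof}

Let $\varepsilon_p:=p^2-\mu_\sigma$. By an \emph{annihilator} we mean an operator $c_\sigma(g)$ with $g$ supported in $\{\varepsilon_p>0,\ |p|\leq2M\}$, or $c_\sigma(g)^*$ with $g$ supported in $\{\varepsilon_p\leq0\}$, where in both cases $|g|\leq1$. Annihilators anticommute, have norm $O(1)$, and vanish on the Fermi sea that fills $\{\varepsilon_p\leq0\}$. We denote the state of this sea by $\omega_0$.

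\begin{lemma}\label{lem:exc}
Uniformly in the annihilators $b$ and $b'$ we have $\|b\Psi\|=O(k^{1/2})$ and $\|bb'\Psi\|=o(k^{1/2})$.
\end{lemma}
\begin{proof}
Let $k\leq\eta\leq1$. Split $b=b_0+b_1$, where $b_0$ contains the momenta with $|\varepsilon_p|<\eta$. Then $\|b_0\|\leq C\eta^{1/2}$. The function $g$ belonging to $b_1$ satisfies $\|g/\varepsilon\|\leq C\eta^{-1/2}$ and $\|g/\varepsilon\|_\infty\leq\eta^{-1}$. From $K\Psi=0$ we get
\begin{equation}\label{eom}
(K+\varepsilon_p)c_p\Psi=-j_p\Psi,\qquad(K-\varepsilon_p)c_p^*\Psi=j_p^*\Psi .
\end{equation}
If $b_1=c(g)$, the first equation together with (\ref{j1}) and (\ref{j3}) gives
\[
\|b_1\Psi\|\leq\|j(g/\varepsilon)\Psi\|\leq C(k\eta^{-1/2}+k^{3/2}\eta^{-1})\leq Ck\eta^{-1/2}.
\]
Let $b_1=c(g)^*$ and let $s\geq1$ be arbitrary. We use the second equation together with (\ref{j1}) and (\ref{j2}) for $M=4s$. This gives $\|\Pi_sb_1\Psi\|\leq\|\Pi_sj(g/\varepsilon)^*\Psi\|\leq C_sk\eta^{-1/2}$. For the remaining part the same equation gives
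\[
s^2\|(1-\Pi_s)b_1\Psi\|^2\leq\omega\bigl(c(g)j(g)^*\bigr)=\omega\bigl(\{c(g),j(g)^*\}\bigr)-\bigl(j(g)\Psi,c(g)\Psi\bigr).
\]
The first term on the right is $O(k)$ because $\{c_x,j_y^*\}=\delta(x-y)W_x-w(x-y)c_y^*c_x$. The second is $O(k)$ by (\ref{j1}) and (\ref{j3}) for $M=4$. So in both cases
\[
\|b_1\Psi\|\leq C_sk\eta^{-1/2}+Ck^{1/2}/s,
\]
with $C$ independent of $s$. The choice $\eta=k$, $s=1$ proves the first claim. For the second use $\|bb'\Psi\|\leq C(\eta+\|b_1\Psi\|+\|b_1'\Psi\|)$ with $\eta=k^{2/3}$, and let $s\to\infty$ after $k\to0$.
\end{proof}

\begin{lemma}\label{lem:contact}
Let $M\geq8$ be fixed and $\sigma\neq\tau$. In the original units
\begin{equation}
\|\Gamma_0^{\sigma\tau}\Psi\|^2=\rho_\sigma\rho_\tau-2\alpha J_{\sigma\tau}(Mk)+o(k^7).
\end{equation}
\end{lemma}
\begin{proof}
We stay in the rescaled units, where the right side reads $\rho_\sigma\rho_\tau-2\alpha kJ_{\sigma\tau}(M)+o(k)$. For $0\leq t\leq1/k$ define
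\[
g^+_\sigma:=1_{\{\varepsilon_p>0\}}\chi_Me^{-t|\varepsilon_p|},\quad g^-_\sigma:=1_{\{\varepsilon_p\leq0\}}e^{-t|\varepsilon_p|},\quad u_\sigma:=c_\sigma(g_\sigma^+),\quad h_\sigma:=c_\sigma(g^-_\sigma)^*.
\]
The operators $u_\sigma,h_\sigma$ are annihilators with norms at most $C(1+t)^{-1/2}$. Put $A:=h_\tau^*h_\sigma^*$, $B:=u_\tau u_\sigma$ and $Y(t):=A^*B$.

At $t=0$ we have $d_{0\sigma}=u_\sigma+h_\sigma^*$. Hence $n_\sigma:=d_{0\sigma}^*d_{0\sigma}=\omega_0(n_\sigma)+m_\sigma$, where
\[
m_\sigma=u_\sigma^*u_\sigma-h_\sigma^*h_\sigma+u_\sigma^*h_\sigma^*+h_\sigma u_\sigma .
\]
Translation invariance gives $\omega(h_\sigma u_\sigma)=0$, so $\omega(m_\sigma)=O(k)$ by Lemma~\ref{lem:exc}. By (\ref{scaled}) with the cutoff $M/2$, the density of particles with $|p|>M$ is $O(k^2)$. Hence $\omega(n_\sigma)=\rho_\sigma+O(k^2)$. In particular $\omega_0(n_\sigma)\to\rho_\sigma$, that is, $\mu_\sigma\to k_\sigma^2$.

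Fields with different spins anticommute. So in each monomial of $m_\sigma m_\tau$ the adjoints of annihilators can be moved to the left at the cost of a sign. A monomial containing factors of both kinds has expectation $O(k^{1/2})\,o(k^{1/2})$ by Lemma~\ref{lem:exc}. Therefore
\begin{equation}\label{wick}
\|\Gamma_0^{\sigma\tau}\Psi\|^2=\omega(n_\sigma n_\tau)=\rho_\sigma\rho_\tau+2\operatorname{Re}\omega(Y(0))+o(k).
\end{equation}

The commutator of $Y(t)$ with $K-\xi V$ is $-Y'(t)$, and $\omega([Y,K])=0$. Thus
\begin{equation}\label{ode}
\frac d{dt}\omega(Y(t))=(A\Psi,[B,\xi V]\Psi)-([A,\xi V]\Psi,B\Psi).
\end{equation}
We evaluate the commutators with the identity
\begin{equation}\label{comm}
[c_{y\tau}c_{x\sigma},\xi V]=c_{y\tau}j_{x\sigma}-c_{x\sigma}j_{y\tau}-w(x-y)c_{y\tau}c_{x\sigma}.
\end{equation}
By (\ref{scaled}), (\ref{j1}) and (\ref{j3}), $\|[A,\xi V]\Psi\|\leq Ck(1+t)^{-1/2}$. By Lemma~\ref{lem:exc}, $\|B\Psi\|\leq Ck^{1/2}(1+t)^{-1/2}$. So the last term in (\ref{ode}) is $O(k^{3/2}(1+t)^{-1})$.

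Let $S:=\int\check g_\sigma^+(x)\check g_\tau^+(x)\Gamma_x^{\sigma\tau}dx$. Then $\{u_\tau,\tilde\jmath_\sigma(g_\sigma^+)\}=-\{u_\sigma,\tilde\jmath_\tau(g_\tau^+)\}=\alpha kS$. By (\ref{j3}), (\ref{j1}) and Lemma~\ref{lem:exc},
\[
u_\tau j_\sigma(g^+_\sigma)\Psi=\alpha kS\Psi-\tilde\jmath_\sigma(g^+_\sigma)u_\tau\Psi+O(k^{3/2})=\alpha kS\Psi+O(k^{3/2}).
\]
The second term in (\ref{comm}) makes the same contribution to $[B,\xi V]\Psi$. The third contributes $-\alpha kS\Psi+O(k^2)$, by (\ref{scaled}) and $\|\nabla\check g^+_\tau\|_2\leq C$. Hence $[B,\xi V]\Psi=\alpha kS\Psi+O(k^{3/2})$.

By Wick's theorem and Lemma~\ref{lem:exc}, uniformly in $x$,
\[
\omega(A^*\Gamma_x^{\sigma\tau})=\omega_0(A^*\Gamma_x^{\sigma\tau})+O(k^{1/2})=\check g_\sigma^-(x)\check g_\tau^-(x)+O(k^{1/2}).
\]
Both $\|A\|$ and $\|\check g^+_\sigma\check g^+_\tau\|_1$ are $O((1+t)^{-1})$. So (\ref{ode}) becomes
\[
\frac d{dt}\omega(Y(t))=\alpha k\,\mathcal{I}(t)+O\bigl(k^{3/2}(1+t)^{-1}\bigr),\qquad\mathcal{I}(t):=\int\check g^+_\sigma\check g^+_\tau\check g^-_\sigma\check g^-_\tau\,dx=\omega_0(A^*S).
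\]
Here $\|Y(t)\|$ and $\mathcal{I}(t)$ are $O((1+t)^{-2})$. Integrating up to $t=1/k$ we get $\omega(Y(0))=-\alpha k\int_0^{1/k}\mathcal{I}(t)\,dt+o(k)$. Up to an error that vanishes as $L\to\infty$,
\[
\mathcal{I}(t)=(2\pi)^{-9}\iiint g_\sigma^-(p)\,g_\tau^-(p')\,g_\sigma^+(p+P)\,g_\tau^+(p'-P)\,dp\,dp'\,dP .
\]
The four exponents add up to $-t(2P^2+2P\cdot(p-p'))$. Since $\mu_\sigma\to k_\sigma^2$, dominated convergence shows that $\int_0^{1/k}\mathcal{I}\,dt\to J_{\sigma\tau}(M)$, which in particular is finite. Inserting this into (\ref{wick}) completes the proof.
\end{proof}

\appendix
\section{A No--Clustering Theorem for the Fermi Gas}

Here we prove a quantitative counterpart of Theorem~3 in \cite{gri} that is uniform in the number of particles. We return to the original units. Apart from the boundedness and the range of $w$, only (\ref{margin}), (\ref{K}) and the compactness of the resolvent are used. The tools are the local exclusion bound of Dyson and Lenard \cite{dl}, Herbst's argument \cite{ledoux}, and differential inequalities for densities of the type introduced in \cite{hoho}. For a fixed number of particles Hardy weights were used at the threshold in \cite{bbv}.

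For a set $Z\subset\Lambda$ of at most $n$ points let $Z^r:=\{x:\operatorname{dist}(x,Z)<r\}$. Let $\ell\leq1/k$ be large. For large $L$ the set $Z^{3\ell}$ lies deep inside some fundamental cube of the torus, so we can regard it as a subset of $\R^3$.

\begin{lemma}\label{lem:hardy}
Let $F\geq0$ be a function that vanishes outside $Z^\ell$ and satisfies $F\leq-\Delta$ on $\R^3$. Then $\sum_iF(x_i)\leq C_0(K+n\ell^{-2})$, where $C_0$ does not depend on $n$.
\end{lemma}
\begin{proof}
Fix a normalized $N$--particle function $\psi$ in the form domain. Let $\mathcal{N}(\Omega)$ be the expected number of particles in $\Omega\subset\Lambda$, and let
\[
\mathcal{E}(\Omega):=\sum_i\|1_\Omega(x_i)\nabla_i\psi\|^2+\sum_{i\neq j}\bigl(\psi,1_\Omega(x_i)|w(x_i-x_j)|\psi\bigr).
\]
Denote by $\mathcal{N}_*$ and $\mathcal{E}_*$ the suprema of $\mathcal{N}(Z^{2\ell})$ and $\mathcal{E}(Z^{2\ell})$ over all $Z$ with at most $n$ points. A bounded number of translates of $Z^{2\ell}$ covers $Z^{3\ell}$, so $\mathcal{N}(Z^{3\ell})\leq C\mathcal{N}_*$ and $\mathcal{E}(Z^{3\ell})\leq C\mathcal{E}_*$.

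Tile $\Lambda$ by cubes $Q$ with a side between $\vartheta\ell/2$ and $\vartheta\ell$, where $\vartheta\leq1/2$. The Pauli principle and the Neumann gap give $\mathcal{N}(Q)\leq q+\vartheta^2\ell^2\mathcal{E}(Q)$. Summing over the cubes that meet $Z^{2\ell}$ we get
\begin{equation}\label{a1}
\ell^{-2}\mathcal{N}_*\leq C\vartheta^2\mathcal{E}_*+Cn\vartheta^{-3}\ell^{-2}.
\end{equation}

Divide $Z^{3\ell}\setminus Z^{2\ell}$ into $m$ layers $Z^{r+\ell/m}\setminus Z^r$, and choose one with $\mathcal{E}\leq C\mathcal{E}_*/m$. For $\ell\geq4m$ there are Lipschitz functions with $\zeta^2+\bar\zeta^2=1$ and gradients at most $Cm/\ell$, such that $\zeta=1$ on $Z^{r+1}$ and $\zeta=0$ outside $Z^{r+\ell/m-1}$. We apply the IMS formula to the functions
\[
\psi_A:=\prod_{i\in A}\zeta(x_i)\prod_{i\notin A}\bar\zeta(x_i)\,\psi,\qquad A\subset\{1,\dots,N\}.
\]
Each $\psi_A$ is antisymmetric in the particles of $A$, and also in the remaining ones. For the first group we use (\ref{margin}) and $|\mu_\sigma|\leq\ell^{-2}$. For the second we use $K\geq0$. The two groups interact only inside the chosen layer. Summing over $A$ and taking the supremum over $Z$ we obtain
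\begin{equation}\label{a2}
\tfrac\epsilon2\mathcal{E}_*\leq(\psi,K\psi)+Cm^{-1}\mathcal{E}_*+Cm^2\ell^{-2}\mathcal{N}_* .
\end{equation}
Fix $m$ large and then $\vartheta$ small. Inequalities (\ref{a1}) and (\ref{a2}) give $\mathcal{E}_*+\ell^{-2}\mathcal{N}_*\leq C((\psi,K\psi)+n\ell^{-2})$. Finally, apply $F\leq-\Delta$ after multiplying by a cutoff that equals 1 on $Z^\ell$ and 0 outside $Z^{2\ell}$. This bounds the expectation of $\sum F(x_i)$ by $2\mathcal{E}_*+2\ell^{-2}\mathcal{N}_*$.
\end{proof}

\begin{lemma}\label{lem:exp}
There is $\beta>0$, independent of $n$, with the following property. Let $1\leq r\leq\ell/n$. In every normalized state in the range of $\Pi:=\Pi_{1/\ell}$, the probability of finding at least $j$ particles in $Z^r$ is at most $C_n(nr/\ell)^{\beta j}$.
\end{lemma}
\begin{proof}
The function $U(x):=\ell n^{-1}\sum_{z\in Z}1/\max(1,|x-z|)$ is positive and superharmonic on $\R^3$, so $|\nabla\ln U|^2\leq-4\Delta$. Let $\varphi:=\ln\max(U,1)$. It vanishes outside $Z^\ell$, and
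\[
|\nabla\varphi|^2\leq-4\Delta,\qquad\varphi\leq U^2\leq-4\ell^2\Delta,
\]
where the last step is Hardy's inequality. Put $S:=\sum_i\varphi(x_i)$ and $m(t):=\|\Pi e^{tS}\Pi\|$. Let $\psi$ be a normalized eigenvector of $\Pi e^{tS}\Pi$ with the eigenvalue $m(t)$, and let $\langle\cdot\rangle_t$ denote the expectation in $m(t)^{-1/2}e^{tS/2}\psi$.

Since $K\psi$ lies in the range of $\Pi$, we have $(e^{tS}\psi,K\psi)=m(t)(\psi,K\psi)\leq m(t)\ell^{-2}$. Integration by parts and Lemma~\ref{lem:hardy} give
\[
\langle K\rangle_t\leq\ell^{-2}+\frac{t^2}4\Bigl\langle\sum_i|\nabla\varphi(x_i)|^2\Bigr\rangle_t\leq\ell^{-2}+C_0t^2\bigl(\langle K\rangle_t+n\ell^{-2}\bigr).
\]
For $0\leq t\leq\beta:=(2C_0)^{-1/2}$ this yields $\langle K\rangle_t\leq(n+2)\ell^{-2}$. Using Lemma~\ref{lem:hardy} once more we get $\langle S\rangle_t\leq C_n$. The function $m$ is convex, and $m'/m=\langle S\rangle_t$ wherever it is differentiable. Hence $m(\beta)\leq e^{\beta C_n}$. Since $\varphi\geq\ln(\ell/(nr))$ on $Z^r$, the claim follows from Markov's inequality.
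\end{proof}

\begin{theorem}\label{th:3}
For every $n$ there are $C_n,s_n>0$ such that for $k\leq s\leq s_n$, all large $L$, and all positions and spins
\begin{equation}
\|c_{x_n\sigma_n}\cdots c_{x_1\sigma_1}\Pi_s\|\leq C_ns^{3n/2}.
\end{equation}
\end{theorem}
\begin{proof}
Put $\ell:=1/s$. For a normalized $\psi$ in the range of $\Pi_s$ and $X\in\Lambda^n$ let $\Phi(X)$ be the family of vectors $c_X\psi$, indexed by the spins. Let $\varrho:=\|\Phi\|^2$, and let $B_n<\infty$ be the supremum of $\varrho(X)$ over $X$ and $\psi$. We have to show that $B_n\leq C_n\ell^{-3n}$.

Take the scalar product of (\ref{hier}) with $\Phi$, and use $K\geq0$ and $\|c_XK\psi\|\leq\ell^{-2}B_n^{1/2}$. With $W_X:=\sum_iW_{x_i}$ we get
\begin{equation}\label{a3}
\tfrac12\Delta\varrho\geq\|\nabla\Phi\|^2+\xi V(X)\varrho-(\Phi,|W_X|\Phi)-C_n\ell^{-2}B_n .
\end{equation}

We first prove a weak bound. Let $F:=(\Phi,(1+|W_X|)\Phi)$ and $p:=3n$. By (\ref{a3}), $(1-\Delta)\varrho\leq C_n(F+\ell^{-2}B_n)$. The kernel of $(1-\Delta)^{-1}$ on $\R^{3n}$ decays exponentially and is locally in $L^{p/(p-1)}$. So for large $\ell$
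\[
B_n\leq C_n\sup_{\psi,X}\|F\|_{L^p(B(X,1))}.
\]
By Jensen's inequality $F^p\leq B_n^{p-1}(\Phi,(1+|W_X|)^p\Phi)$. Let $Z$ consist of the points of $X$, and let $N'$ count the particles in $Z^2$. The integral of $(\Phi,(1+|W|)^p\Phi)$ over $B(X,1)$ is at most $C_n(\psi,N'^{\,n+p}1_{\{N'\geq n\}}\psi)$, which is $O(\ell^{-\beta n})$ by Lemma~\ref{lem:exp}. Hence
\begin{equation}\label{a4}
B_n\leq C_n\ell^{-\nu n}\quad\text{for every $n$ and all $\ell$ large depending on $n$}
\end{equation}
holds with $\nu=\beta$.

Next we improve the exponent. We have $(\Phi,|W_X|\Phi)\leq C_nB_{n+1}$. For $1\leq b\leq\ell/(2n)$, Lemma~\ref{lem:exp} bounds the $n$th moment of the number of particles in $Z^b$, so $\int_{B(X,b)}\varrho\leq C_n$. Now apply Lemma~\ref{lem:mean} below to (\ref{a3}). If $b\leq c_n\ell$ with $c_n$ small, the term $C_nb^2\ell^{-2}B_n$ can be absorbed, and
\[
B_n\leq C_n\bigl(b^{-3n}+b^2B_{n+1}\bigr).
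\]
Assume (\ref{a4}) for some $\nu>0$. Iterate the last inequality $m$ times with $b=c\,\ell^{\min(1,2\nu/5)}$, where $c$ is small depending on $n+m$. Since $b^2\ell^{-\nu}\leq\ell^{-\nu/5}$, this gives $B_n\leq C_{n,m}(b^{-3n}+\ell^{-\nu m/5})$. Taking $m$ large we obtain (\ref{a4}) with $\min(3,6\nu/5)$ in place of $\nu$. After finitely many steps we reach $\nu=3$.
\end{proof}

In the last lemma $\av_{X,R}$ denotes the mean value over the ball $B(X,R)\subset\Lambda^n$.

\begin{lemma}\label{lem:mean}
Let $\Phi$ and $\varrho$ be as above and let $1\leq b\leq\ell$. Suppose that $\frac12\Delta\varrho\geq\|\nabla\Phi\|^2+\xi V\varrho-J$ with a constant $J>0$. Then
\[
\sup\varrho\leq C_n\bigl(\sup_X\av_{X,b}\varrho+b^2J\bigr).
\]
\end{lemma}
\begin{proof}
Let $u:=(\varrho+b^2J)^{1/2}$ and $M_j(R):=\sup_X(\av_{X,R}u^j)^{1/j}$ for $1\leq R\leq b$. Choose a cutoff $\zeta$ that depends only on the distance to the set of permutations of $X$, equals 1 up to distance $R$, vanishes beyond $2R$ and has $|\nabla\zeta|\leq1/R$. Testing the hypothesis with $\zeta^2$ gives
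\[
\int\bigl(\|\nabla(\zeta\Phi)\|^2+\xi V\zeta^2\varrho\bigr)\leq\int\bigl(|\nabla\zeta|^2\varrho+J\zeta^2\bigr).
\]
The function $\zeta\Phi$ is antisymmetric, so (\ref{margin}) applies to the left side. Therefore
\begin{equation}\label{a5}
\av_{X,R}\bigl(\|\nabla\Phi\|^2+\xi|V|\varrho\bigr)\leq CR^{-2}M_2(R)^2 .
\end{equation}
We have $|\nabla u|\leq\|\nabla\Phi\|$, and for every $\delta>0$
\[
(\av_{X,R}u^2)^{1/2}\leq\delta R(\av_{X,R}|\nabla u|^2)^{1/2}+C_\delta\av_{X,R}u .
\]
With $\delta$ small, (\ref{a5}) gives $M_2(R)\leq CM_1(R)$.

The hypothesis also implies $-\Delta u\leq\xi|V|\varrho^{1/2}+b^{-2}u$. Since $\av_{X,R}|V|\leq CR^{-3}$, the Schwarz inequality and (\ref{a5}) yield
\[
\av_{X,R}\bigl(\xi|V|\varrho^{1/2}\bigr)\leq CR^{-5/2}M_1(R).
\]
Let $m(t):=\|e^{t\Delta}u\|_\infty$, which is comparable to $M_1(\sqrt t)$ for $1\leq t\leq b^2$. In the identity $e^{t\Delta}u=e^{b^2\Delta}u+\int_t^{b^2}e^{t'\Delta}(-\Delta u)\,dt'$ we use the last bound for $t'\geq1$, and $|V|\leq C$ for $t'\leq1$. This gives
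\[
m(t)\leq m(b^2)+C\int_t^{b^2}\bigl[(1+t')^{-5/4}+b^{-2}\bigr]m(t')\,dt'\qquad(0\leq t\leq b^2).
\]
By Gronwall's inequality $\sup u=m(0)\leq Cm(b^2)\leq CM_2(b)$, which is the claim.
\end{proof}

\end{document}
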